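# Undecidable spectral problems in rotation $C^*$-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spectrum of a self-adjoint polynomial in the generators of a rotation $C^*$-algebra can be approximated as closely as one likes by eigenvalues of finite matrices. We show that the simplest exact questions about such spectra are nevertheless undecidable. No algorithm can tell whether a gap of a block tridiagonal operator of Harper type, given by three integer matrices, stays open for all nonzero values of the rotation angle. Thus there is an undecidable spectral gap problem for a single electron on a periodic planar lattice in a uniform magnetic field.

It follows from the same construction that positivity is undecidable in the integral group ring of the Heisenberg group, and that among groups of polynomial growth it is decidable precisely for the virtually abelian ones. The natural analogue of Hilbert's seventeenth problem has a negative answer for the Heisenberg group, and the coupling constant at which a linear family of band operators becomes positive can be a noncomputable number. For systems with several degrees of freedom, positivity is undecidable at every fixed irrational angle.

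## 1. Introduction

Let $\{e_n:n\in\mathbb Z\}$ be the usual basis of $\ell^2(\mathbb Z)$. For $\alpha,x$ in $\mathbb T=\mathbb R/\mathbb Z$ consider the unitary operators
$$
Ue_n=e_{n+1},\qquad Ve_n=e^{2\pi i(x+n\alpha)}e_n. \tag{1.1}
$$
They satisfy $VU=e^{2\pi i\alpha}UV$, and as $x$ varies they give a faithful family of representations of the rotation $C^*$-algebra $\mathcal A_\alpha$. The discretized Hamiltonians of one-dimensional quantum systems belong to these algebras, with $\alpha$ determined by the step size. Arveson [1] asked whether their spectra can be computed at all, and he showed how to recover them from the eigenvalues of finite sections.

The problem of *approximating* these spectra is now well understood. There are explicit rates of convergence [5] and algorithms with two-sided error control [7], [14]. But one usually computes a spectrum in order to settle some question about it. A typical example concerns the block tridiagonal operators
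$$
H=A_0+A_1U+A_1^*U^*+A_2V+A_2^*V^* \tag{1.2}
$$
on $\ell^2(\mathbb Z)\otimes\mathbb C^r$, where $A_0=A_0^*$, $A_1$ and $A_2$ are $r\times r$ integer matrices. Write $\sigma_\alpha(H)$ for the spectrum of $H$ in $M_r(\mathcal A_\alpha)$. This is the spectrum of an electron hopping between nearest neighbors of a square lattice, with $r$ orbitals at each site and magnetic flux $\alpha$ through each cell. Plotting it against $\alpha$ produces a picture like Hofstadter's butterfly [16], and one wants to know whether a gap seen in the picture stays open as the flux varies.

For the almost Mathieu operator, the question whether gaps stay open is the dry Ten Martini problem, which has been settled only recently (see [2] and the introduction of [10]). For a single rational $\alpha$, Floquet theory and Tarski's decision procedure [24] answer such questions mechanically. It is reasonable to ask for a procedure which handles all $\alpha$.

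We will show that there is none. *No algorithm can decide, from the matrices $A_0,A_1,A_2$, whether $0\notin\sigma_\alpha(H)$ for every $\alpha\ne0$.* This remains true when $r$ is a suitable fixed number, and when one is promised that the gap either is at least a power of $|\alpha|$ or else closes for infinitely many $\alpha$ (Theorem 5.1).

There is a scalar counterpart. The algebras $\mathcal A_\alpha$ are the fibers of the $C^*$-algebra of the Heisenberg group $\Gamma$, which is generated by $U,V$ subject to the condition that $W=VUV^{-1}U^{-1}$ be central. *No algorithm can decide whether a self-adjoint element of $\mathbb Z\Gamma$ is positive* (Theorem 5.2). This determines exactly which groups of polynomial growth have a decidable positivity problem. It also shows that positivity cannot always be certified by sums of squares, even with denominators. Approximation itself fails for generalized eigenvalue problems: *there are $f_0,f_1\in\mathbb Z\Gamma$ such that the least $\lambda\ge0$ for which $f_0+\lambda f_1\ge0$ is not a computable number* (Theorem 5.5).

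Let us compare this with earlier negative results.

- The lower bounds in the solvability complexity index hierarchy [13], [7], [6] concern operators presented by infinitely many matrix entries or by a program. There a computation can be written directly into the potential.
- The undecidability theorems of Cubitt, Perez-Garcia and Wolf [8] and of Bausch, Cubitt and Watson [3] concern interacting many-body systems, whose states can store a tape.
- Mehta, Slofstra and Zhao [21] proved that positivity is undecidable in tensor products of free algebras. Grabowski [11] proved that injectivity is undecidable in the group ring of a product of lamplighter groups. These algebras have exponential growth.

The operators 1.2 describe one particle on a line, with coefficients that are trigonometric polynomials of degree one, and they have no evident place to store anything. We know of no earlier undecidability theorem of this kind for rotation algebras or for the Heisenberg group.

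The memory we use is the continued fraction expansion of $\alpha$. An orbit of the rotation which starts at a suitable point and passes through a nest of small intervals determines a list of integers, by the number of its visits to each interval. Every list occurs for some $\alpha$. We construct an operator which counts the visits and evaluates a given polynomial on the result, and then we appeal to the unsolvability of Hilbert's tenth problem.

Some of the ingredients are familiar. Counting with unipotent matrices comes from the theory of weighted automata [4]. Enforcing a discrete condition by a large penalty goes back at least to Richardson [22], and Kieu [18] encoded Diophantine equations in Hamiltonians by using one oscillator for each unknown. The new point is that any number of unknowns can be extracted from a single rotation, using only rational functions of $U$ and $V$.

Section 2 shows that one may work with rational functions instead of polynomials. The counting operator is constructed in section 3 and the orbits in section 4. The main results are deduced in section 5. In the appendix we fix an irrational $\alpha$ and consider systems with several degrees of freedom.

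## 2. Rational functions of the generators

For use in the appendix we allow some extra commuting variables. Let $G=\Gamma\times\mathbb Z^l$, where $l\ge0$, and let $Y_1,\dots,Y_l$ be the generators of $\mathbb Z^l$. A point $\omega=(\alpha,x,y)$ of $\mathbb T\times\mathbb T\times\mathbb T^l$ determines a representation $f\mapsto f(\omega)$ of $\mathbb CG$ on $\ell^2(\mathbb Z)$, by 1.1 and $Y_j=e^{2\pi iy_j}$.

The functions $\omega\mapsto g(\omega)e_0$, $g\in G$, form an orthonormal basis of $L^2(\mathbb T^{2+l};\ell^2(\mathbb Z))$, so the direct integral of these representations is the regular representation. The matrix entries of $f(\omega)$ are continuous in $\omega$. Hence $f$ is positive in $C^*(G)$ iff $f(\omega)\ge0$ for all $\omega$, and it is enough to check this on a dense set.

We fix a central element $h$, equal either to $(2-W-W^*)/4$ or to $(2-Y_l-Y_l^*)/4$. Its value at $\omega$ is $\sin^2\pi\alpha$ or $\sin^2\pi y_l$. Put
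$$
\Omega=\{\omega: h(\omega)\ne0\}.
$$
The functions considered below are defined on $\Omega$, and their values are finite matrices of operators on $\ell^2(\mathbb Z)$. We call a function *scalar* if these matrices are $1\times1$.

**Definition 2.1.**

1. A *pencil* is a matrix whose entries are linear combinations, with rational coefficients, of $1,U^{\pm1},V^{\pm1},Y_1^{\pm1},\dots,Y_l^{\pm1}$.
2. A square matrix function $D$ is *regular* if $D(\omega)$ is invertible throughout $\Omega$ and $\|D(\omega)^{-1}\|\le Ch(\omega)^{-K}$ for some constants $C,K$.
3. A function is *rational* if it has the form $\beta D^{-1}\gamma$, where $D$ is a regular pencil and $\beta,\gamma$ are constant matrices over $\mathbb Q$.

To compute a rational function means to compute such a triple $(\beta,D,\gamma)$. For fixed $\alpha$, a rational function is norm-continuous in $(x,y)$.

The next two results are standard linearization arguments (see [15]). We include them to make it clear that they are effective and valid at every point of $\Omega$.

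**Proposition 2.2.** *Every matrix over $\mathbb QG$ is rational. Sums, products, adjoints and block matrices of rational functions are rational, and so is the inverse of a regular rational function. All these operations are computable.*

*Proof.* A pencil $L$ is the upper right corner of
$$
\begin{pmatrix}1&-L\\0&1\end{pmatrix}^{-1}.
$$
Let $T_j=\beta_jD_j^{-1}\gamma_j$. The sum $T_1+T_2$ is obtained from the pencil $D_1\oplus D_2$, and the adjoint of $T_1$ from $D_1^*$. For the product we have
$$
T_1T_2=\begin{pmatrix}\beta_1&0\end{pmatrix}
\begin{pmatrix}D_1&-\gamma_1\beta_2\\0&D_2\end{pmatrix}^{-1}
\begin{pmatrix}0\\ \gamma_2\end{pmatrix}.
$$
Block matrices and matrices over $\mathbb QG$ are built from these operations. Finally, suppose that $T=\beta D^{-1}\gamma$ is regular. The Schur complement of $D$ in
$$
\begin{pmatrix}D&\gamma\\ \beta&0\end{pmatrix}
$$
is $-T$. So this pencil is regular, and the lower right corner of its inverse is $-T^{-1}$. ∎

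**Proposition 2.3.** *Given a self-adjoint rational function $T$, one can compute a self-adjoint pencil $H$ with integer coefficients such that, for each $\omega\in\Omega$, $H(\omega)$ is invertible iff $T(\omega)$ is. If $T$ is regular then so is $H$.*

*Proof.* Write $T=\beta D^{-1}\gamma$ and put
$$
E=\begin{pmatrix}0&D\\D^*&0\end{pmatrix},\qquad
g=\begin{pmatrix}\gamma\\ \beta^*\end{pmatrix},\qquad
H=\begin{pmatrix}E&g\\g^*&0\end{pmatrix}.
$$
The pencil $E$ is regular, and its Schur complement in $H$ is $-g^*E^{-1}g=-T^*-T=-2T$. It remains to multiply $H$ by a common denominator of its coefficients. ∎

To return from rational functions to *scalar* polynomials we need the following known fact.

**Lemma 2.4.** *Let $Q\in\mathbb CG$, fix $\alpha$, and suppose that $Q(\alpha,x,y)$ is not identically zero. Then $Q(\alpha,x,y)$ has dense range for almost every $(x,y)$.*

*Proof.* We can write
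$$
Q^*(\alpha,x,y)e_n=\sum_{j=a}^b g_j(x+n\alpha,y)e_{n+j},
$$
where the $g_j$ are trigonometric polynomials and $g_a,g_b$ are nonzero. For almost every $(x,y)$, neither $g_a$ nor $g_b$ vanishes at any of the points $(x+n\alpha,y)$. A vector in the kernel of $Q^*$ is then determined by $b-a$ consecutive coordinates, so the projection $\Pi(x,y)$ onto the kernel has trace at most $b-a$.

Since $\Pi(x+\alpha,y)=U^*\Pi(x,y)U$, the integral of $\langle\Pi(x,y)e_n,e_n\rangle$ over $(x,y)$ does not depend on $n$. These integrals have a finite sum, hence they all vanish. ∎

**Proposition 2.5.** *Given self-adjoint scalar rational functions $T_0,T_1$, one can compute self-adjoint elements $f_0,f_1\in\mathbb ZG$ with the following property. Let $\lambda\in\mathbb R$, and let $\alpha$ be such that $\Omega_\alpha=\{(x,y):(\alpha,x,y)\in\Omega\}$ is nonempty. Then $f_0+\lambda f_1$ is positive at all points $(\alpha,x,y)$ iff $T_0+\lambda T_1$ is positive at all those with $(x,y)\in\Omega_\alpha$.*

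*Proof.* Write the column $(T_0,T_1)^t$ as $\beta D^{-1}\gamma$, with $D$ of size $r$. We look for a nonzero solution of
$$
DX=\gamma Q,\qquad X\in(\mathbb QG)^r,\quad Q\in\mathbb QG,
$$
by the counting argument customarily used to verify Ore's condition. Let $B_n$ be the ball of radius $n$ in $G$. If the unknowns are supported in $B_n$, we have $r|B_{n+1}|$ linear equations over $\mathbb Q$ in $(r+1)|B_n|$ variables. Since $G$ has polynomial growth, the second number exceeds the first for some $n$. So a nonzero solution can be found by searching.

Now $\mathbb QG$ is a free module over the central subring $\mathbb Q[W,W^{-1}]$, with the ordered monomials in $U,V,Y_1,\dots,Y_l$ as a basis. Divide $(X,Q)$ by the greatest common divisor of all its coordinates. The coordinates then have no common complex root, so $(X,Q)$ does not vanish identically in $(x,y)$ for any value of $\alpha$.

Fix $\alpha$ as in the statement. The set $\Omega_\alpha$ is open and has full measure, and $X=D^{-1}\gamma Q$ there. Hence $Q(\alpha,x,y)$ is not identically zero. By Lemma 2.4 it has dense range almost everywhere.

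Let $f_j=Q^*(\beta X)_j$. After multiplying $(X,Q)$ by an integer we have $f_j\in\mathbb ZG$. On $\Omega$ we have $f_j=Q^*T_jQ$, so $f_j$ is self-adjoint and
$$
f_0+\lambda f_1=Q^*(T_0+\lambda T_1)Q .
$$
Thus for almost every $(x,y)$, one of the operators $f_0+\lambda f_1$ and $T_0+\lambda T_1$ is positive iff the other is. The assertion follows by continuity in $(x,y)$. ∎

## 3. An operator which counts

Imagine that certain sites of $\mathbb Z$ carry marks. A walker sets out to the right from a site marked $s_0$. It counts the sites marked $a_1$ until it reaches one marked $s_1$, then it counts the sites marked $a_2$ until it reaches one marked $s_2$, and so on. We want an operator which evaluates a polynomial on these counts.

The marks available to us will be continuous functions of $x+n\alpha$, so they cannot be confined to the values 0 and 1. The operator must therefore be protected against intermediate values.

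**Definition 3.1.** A *system of markers* is a family $s_0,s_1,\dots,s_k,a_1,\dots,a_k$ of functions $\mathbb Z\to[0,1]$, regarded as diagonal operators. Its *defects* are
$$
d_0=s_0(1-s_0),\qquad d_i=d_0+s_i(1-s_i)+a_i(1-a_i),\quad 1\le i\le k.
$$
The *rounded system* $\hat s_i,\hat a_i$ is obtained by replacing values $\le1/2$ with 0 and the other values with 1. A hat on any other symbol means that it refers to the rounded system.

Fix such a system, a number $0<\epsilon<1$, and a real polynomial $\Psi$ in $k$ variables, of degree at most $\kappa$. In this section $C$ denotes constants which can be computed from $k$, $\kappa$ and a bound for the coefficients of $\Psi$. They do not depend on $\epsilon$ or on the markers.

Let $v(\nu)\in\mathbb C^J$ be the column of all monomials in $\nu=(\nu_1,\dots,\nu_k)$ of degree at most $\kappa$, in order of increasing degree. Increasing $\nu_i$ by one replaces $v(\nu)$ with $E_iv(\nu)$, where $E_i$ is a lower triangular integer matrix with ones on the diagonal. Let $\phi$ and $\iota$ be the row vectors satisfying $\phi v(\nu)=\Psi(\nu)$ and $\iota v(\nu)=1$. Put $S=kJ$, $\rho=1-\epsilon$, and
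$$
K_i=(1-s_0)\bigl(1+a_i(E_i-1)\bigr),
$$
an operator on $\ell^2(\mathbb Z)\otimes\mathbb C^J$. Given $\psi\in\ell^2(\mathbb Z)$, consider the equations
$$
\begin{aligned}
w_0&=s_0\psi\otimes v(0),\\
u_i&=\rho U\bigl(w_{i-1}+(1-s_i)K_iu_i\bigr),\qquad w_i=s_iK_iu_i,\qquad 1\le i\le k.
\end{aligned}\tag{3.2}
$$
Here $u_i(n)$ records the state of a walker arriving at $n$ during the $i$th stage.

With $u=(u_1,\dots,u_k)$, these equations take the form
$$
u=\rho U(b\psi+Mu),\qquad w_k=Lu.
$$
The operators $b,M,L$ act site by site. The matrix $M$ is lower triangular of size $S$, and its diagonal entries are the contractions $(1-s_i)(1-s_0)$. So each diagonal entry of $1-\rho UM$ has an inverse of norm at most $1/\epsilon$, and back substitution gives
$$
\|(1-\rho UM)^{-1}\|\le C\epsilon^{-S}. \tag{3.3}
$$
Thus 3.2 has a unique solution, and $\|u\|\le C\epsilon^{-S}\|\psi\|$. We define
$$
F(\psi)=\operatorname{Re}\langle\phi Lu,\iota Lu\rangle,\qquad
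\Delta(\psi)=\bigl(\|d_0\psi\|^2+\|du\|^2\bigr)^{1/2},
$$
where $du=(d_1u_1,\dots,d_ku_k)$.

For the rounded system everything is explicit. Let $n$ be a site with $\hat s_0(n)=1$. Put $t_0=n$, and let $t_i$ be the first site after $t_{i-1}$ at which $\hat s_i=1$. Call $n$ *successful* if $t_1,\dots,t_k$ all exist and $\hat s_0$ vanishes on $(n,t_k]$. In that case put $t(n)=t_k$, and let $\nu_i(n)$ be the number of sites in $(t_{i-1},t_i]$ at which $\hat a_i=1$.

**Lemma 3.4.** *For every $\psi$ we have*
$$
\hat F(\psi)=\sum_{n\text{ successful}}\rho^{2(t(n)-n)}\,\Psi(\nu(n))\,|\psi(n)|^2 .
$$
*If $\psi=e_n$ with $n$ successful, then $\hat u_i$ is supported in $(t_{i-1},t_i]$.*

*Proof.* Take $\psi=e_n$ and solve 3.2 from left to right. If $\hat s_0(n)=0$ the solution is zero. Otherwise the vector $v(0)$ leaves $n$ and is multiplied by $\rho$ at each step. When a multiple of $v(\nu)$ arrives at a site during stage $i$, the operator $\hat K_i$ annihilates it if $\hat s_0=1$ there. If not, $\hat K_i$ adds the value of $\hat a_i$ to $\nu_i$. The vector then passes to the next stage if $\hat s_i=1$, and remains in stage $i$ if $\hat s_i=0$.

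The resulting sequences are square summable, so they form the solution. Hence $\hat w_k=0$ unless $n$ is successful, in which case
$$
\hat w_k=\rho^{t(n)-n}\,e_{t(n)}\otimes v(\nu(n)).
$$
If $n<n'$ are both successful then $t(n)<n'<t(n')$. So there are no cross terms, and the formula follows. ∎

**Lemma 3.5.** *One can compute an integer $R$, from the same data as the constants $C$, such that*
$$
|F(\psi)-\hat F(\psi)|\le\epsilon\|\psi\|^2+R\,\epsilon^{-4S-1}\Delta(\psi)^2 .
$$

*Proof.* A number $s\in[0,1]$ differs from its rounded value by at most $2s(1-s)$. The entries of $M$ and $L$ which act on $u_i$ are polynomials in $s_0,s_i,a_i$ alone. Therefore
$$
\|(b-\hat b)\psi\|\le C\|d_0\psi\|,\qquad
\|(M-\hat M)\xi\|+\|(L-\hat L)\xi\|\le C\|d\xi\| \tag{3.6}
$$
for all $\psi$ and $\xi$. Subtracting the equations for $u$ and $\hat u$ gives two expressions for the difference:
$$
\begin{aligned}
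u-\hat u&=(1-\rho U\hat M)^{-1}\rho U\bigl((b-\hat b)\psi+(M-\hat M)u\bigr)\\
&=(1-\rho UM)^{-1}\rho U\bigl((b-\hat b)\psi+(M-\hat M)\hat u\bigr).
\end{aligned}\tag{3.7}
$$
The estimate 3.3 applies to the rounded system too. So the first expression and 3.6 yield
$$
\|Lu-\hat L\hat u\|\le\|(L-\hat L)u\|+C\|u-\hat u\|\le C\epsilon^{-S}\Delta(\psi).
$$
Both $Lu$ and $\hat L\hat u$ have norm at most $C\epsilon^{-S}\|\psi\|$. Hence
$$
|F(\psi)-\hat F(\psi)|\le C\epsilon^{-2S}\|\psi\|\,\Delta(\psi),
$$
and the result follows from the inequality of the arithmetic and geometric means. ∎

We define the *counting operator* $T$ to be the bounded self-adjoint operator on $\ell^2(\mathbb Z)$ whose quadratic form is
$$
\langle T\psi,\psi\rangle=F(\psi)+R\,\epsilon^{-4S-1}\Delta(\psi)^2+2\epsilon\|\psi\|^2 .
$$
Explicitly, with $X=(1-\rho UM)^{-1}\rho Ub$,
$$
T=\operatorname{Re}(X^*L^*\iota^*\phi LX)+R\,\epsilon^{-4S-1}(d_0^2+X^*d^2X)+2\epsilon. \tag{3.8}
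$$

**Theorem 3.9.**

(i) *If $\Psi\ge0$ on $\{0,1,2,\dots\}^k$, or if $\hat s_0=0$, then $T\ge\epsilon$.*

(ii) *Suppose that the site $0$ is successful, that $d_0(0)\le\epsilon^{4S+1}$, and that $d_i\le\epsilon^{4S+1}$ on $(t_{i-1},t_i]$ for $1\le i\le k$. Then*
$$
\langle Te_0,e_0\rangle\le(1-\epsilon)^{2t_k}\,\Psi(\nu(0))+C\epsilon .
$$

*Proof.* By Lemma 3.5,
$$
\hat F(\psi)+\epsilon\|\psi\|^2\le\langle T\psi,\psi\rangle
\le\hat F(\psi)+3\epsilon\|\psi\|^2+2R\,\epsilon^{-4S-1}\Delta(\psi)^2 .
$$
The first inequality and Lemma 3.4 give (i).

For (ii), take $\psi=e_0$ and put $\eta=\epsilon^{4S+1}$. Since $\hat u_i$ is supported in $(t_{i-1},t_i]$, we have $\|d\hat u\|\le\eta\|\hat u\|\le C\eta\epsilon^{-S}$. The second expression in 3.7, together with 3.3 and 3.6, gives $\|u-\hat u\|\le C\eta\epsilon^{-2S}$. Since $\|d\|\le1$, we obtain
$$
\Delta(e_0)\le\eta+\|d\hat u\|+\|u-\hat u\|\le C\epsilon^{2S+1}.
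$$
Now use the second inequality and Lemma 3.4. ∎

*Remark.* The two parts make very different demands. Part (i) holds however badly the markers fail to be projections. Part (ii) requires each marker to be nearly 0 or 1 only during the stage in which it is read. We will need both features, since the markers used in one stage cannot be controlled during later stages.

## 4. Orbits with prescribed visits

In this section $G=\Gamma$ and $h=\sin^2\pi\alpha$. We write $\mathbb N$ for the positive integers and $\|\xi\|_{\mathbb T}$ for the distance from a real number $\xi$ to $\mathbb Z$. The notation $A\asymp B$ means that $A/B$ lies between two positive constants as $N\to\infty$.

**Lemma 4.1.** *Fix $(n_1,\dots,n_k)\in\mathbb N^k$. Suppose that for large integers $N$ we are given a reduced fraction $\alpha_1=p_1/N$ and a smooth function $z$ on $I=[\alpha_1,\alpha_1+1/N]$, with $z\asymp N^{-3}$ and $z'=O(1/N)$ uniformly.*

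*Then for large $N$ there are a rational number $\alpha=\alpha_1+O(N^{-4})$ in $I$, with denominator $q\asymp N^{2k+1}$, and integers*
$$
0=t_0<t_1<\dots<t_k=O(N^{2k-1}),
$$
*such that the points $\xi_t=t\alpha-z(\alpha)$ behave as follows in each interval $t_{i-1}<t\le t_i$.*

1. *$\|\xi_t\|_{\mathbb T}=O(N^{-2i-3})$ for $t=t_i$.*
2. *$\|\xi_t\|_{\mathbb T}\asymp N^{-2i-1}$ for $n_i-1$ other values of $t$.*
3. *$\|\xi_t\|_{\mathbb T}\ge cN^{-2i+1}$ for all remaining values, where $c>0$ is a constant.*

*Proof.* We construct reduced fractions $\alpha_i=p_i/q_i$ in $I$, for $1\le i\le k+1$. Writing
$$
z_i(\beta)=z(\beta)-\sum_{j=1}^{i}n_j(q_j\beta-p_j),
$$
we require that
$$
q_i\asymp N^{2i-1},\qquad z_{i-1}(\alpha_i)\asymp N^{-2i-1},
$$
and that $\alpha_{i+1}-\alpha_i=1/(q_iq_{i+1})$ for $i\le k$. The given $\alpha_1$ has the required properties.

Suppose that $\alpha_1,\dots,\alpha_i$ have been found, with $i\le k$. Then $z_{i-1}'=O(N^{2i-3})$ on $I$. Put
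$$
q^*=n_i/z_{i-1}(\alpha_i)\asymp N^{2i+1}.
$$
The integers $q$ for which $pq_i-qp_i=1$ has an integer solution $p$ form a residue class modulo $q_i$. Choose one of them with
$$
Aq_i\le q-q^*<(A+1)q_i,
$$
where $A\ge1$ is a constant to be fixed. Then $p/q-\alpha_i=1/(qq_i)$, and
$$
z_i(p/q)=z_{i-1}(p/q)-\frac{n_i}{q}
=\frac{n_i(q-q^*)}{qq^*}+O\Bigl(\frac{N^{2i-3}}{qq_i}\Bigr).
$$
For large $N$ the first term is $\asymp AN^{-2i-3}$ and the second is $O(N^{-2i-3})$, with constants independent of $A$. If $A$ is large enough we conclude that $z_i(p/q)\asymp N^{-2i-3}$. So we may take $\alpha_{i+1}=p/q$.

Now let $\alpha=\alpha_{k+1}$ and $t_i=n_1q_1+\dots+n_iq_i$. For $i\le k$ we have
$$
\theta_i:=q_i\alpha-p_i=q_i\sum_{j=i}^k\frac1{q_jq_{j+1}}\asymp N^{-2i-1},
$$
and therefore
$$
z_i(\alpha)=z_k(\alpha)+\sum_{j>i}n_j\theta_j=O(N^{-2i-3}).
$$
For $0\le j<n_iq_i$ we have, modulo 1,
$$
\xi_{t_i-j}=-z_i(\alpha)-\frac{jp_i}{q_i}-\frac{j}{q_i}\theta_i .
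$$
The value $j=0$ gives (1). The $n_i-1$ nonzero multiples of $q_i$ give (2). For every other $j$ the middle term is at distance at least $1/q_i$ from $\mathbb Z$, while the other two terms are $O(N^{-2i-1})$. This gives (3). ∎

We now choose the markers. The starting point of the orbit has to be singled out by a rational function of $W$. For this purpose we put
$$
z(\alpha)=\frac1\pi\arctan\bigl(8\sin^32\pi\alpha\bigr),
\qquad\text{so that}\qquad
e^{2\pi iz(\alpha)}=\frac{1-(W-W^*)^3}{1+(W-W^*)^3}.
$$
Given $k$ and a degree bound $\kappa$, let $S$ be as in section 3. Put $m=k(4S+1)+1$ and $\epsilon=h^k/2$, and define
$$
g_i(\xi)=\frac{h^{2im}}{h^{2im}+\sin^{2m}\pi\xi},\qquad 1\le i\le k+1.
$$
The function $g_i$ is close to 1 when $\|\xi\|_{\mathbb T}$ is much smaller than $h^i$, and close to 0 when it is much larger. At a point $(\alpha,x)\in\Omega$ our markers are
$$
\begin{gathered}
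a_i(t)=g_i(x+t\alpha),\qquad s_i(t)=g_{i+1}(x+t\alpha),\qquad 1\le i\le k,\\
s_0(t)=g_{k+1}\bigl(x+t\alpha+z(\alpha)\bigr).
\end{gathered}\tag{4.2}
$$

**Theorem 4.3.** *Let $\Phi$ be a real polynomial in $k$ variables, and let $T(\alpha,x)$ be the counting operator of the markers 4.2 and the polynomial $\Psi=\nu_1\cdots\nu_k\Phi$.*

(i) *If $\Phi\ge0$ on $\mathbb N^k$, then $T\ge h^k/2$ throughout $\Omega$.*

(ii) *If $\Phi$ takes a negative value on $\mathbb N^k$, then there are arbitrarily small positive rational numbers $\alpha$ such that $T(\alpha,x)$ fails to be positive for some $x$ and fails to be invertible for some $x$.*

(iii) *If $\Phi$ has rational coefficients, then $T$ is a rational function which can be computed from $\Phi$.*

*Proof.* Part (i) is Theorem 3.9 (i).

For (iii), note that the diagonal operator with entries $\sin^2\pi(x+t\alpha)$ is $(2-V-V^*)/4$. The denominator of $g_i$ is at least $h^{2im}$, and the denominator of $e^{2\pi iz}$ has modulus at least 1. So the markers are rational by Proposition 2.2, and so are $\epsilon^{\pm1}$. By 3.3 the function $1-\rho UM$ is regular. Hence 3.8 exhibits $T$ as a rational function.

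To prove (ii), choose $n\in\mathbb N^k$ with $\Phi(n)<0$. Apply Lemma 4.1 to $\alpha_1=1/N$ and the function $z$ above, and take $x=-z(\alpha)$. Then $h\asymp N^{-2}$ and $x+t\alpha=\xi_t$. We examine the markers on the interval $(t_{i-1},t_i]$.

In cases (1) and (2) of the lemma, the ratio $|\sin\pi\xi_t|/h^i$ is $O(1/N)$. In case (3) it is at least a constant times $N$. So $\hat a_i=1$ at exactly $n_i$ sites of the interval.

The ratio $|\sin\pi\xi_t|/h^{i+1}$ is $O(1/N)$ in case (1), and at least a constant times $N$ in cases (2) and (3). So $\hat s_i=1$ at $t_i$ and nowhere else in the interval.

Finally, $s_0(t)=g_{k+1}(t\alpha)$, so that $s_0(0)=1$. For $0<t\le t_k$ we have $t<q$. Hence $\|t\alpha\|_{\mathbb T}\ge1/q$, which is at least a constant times $Nh^{k+1}$.

It follows that for large $N$ the site 0 is successful, that $\nu(0)=n$, and that $d_i=O(N^{-2m})$ on $(t_{i-1},t_i]$. Since $\epsilon^{4S+1}\asymp N^{-2m+2}$, Theorem 3.9 (ii) applies. We have $\epsilon t_k=O(1/N)$, and therefore
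$$
\limsup_{N\to\infty}\,\langle T(\alpha,x)e_0,e_0\rangle\le\Psi(n)<0 .
$$
Thus $T(\alpha,x)$ is not positive when $N$ is large.

Keeping $\alpha$ fixed, put $x'=x+1/(2q)$. Every point $x'+t\alpha+z(\alpha)$ is at distance at least $1/(2q)$ from $\mathbb Z$. So at this phase $\hat s_0=0$, and $T(\alpha,x')\ge\epsilon$ by Theorem 3.9 (i). The bottom of the spectrum of $T(\alpha,\cdot)$ is a continuous function of the phase. It is negative at $x$ and positive at $x'$, hence it vanishes somewhere. ∎

## 5. Applications

We use the theorem of Davis, Putnam, Robinson and Matiyasevich [20] in the following form. For every recursively enumerable set $\Sigma\subseteq\mathbb N^j$ there is an integer polynomial $P$ such that
$$
a\in\Sigma\iff P(a,n)=0\ \text{ for some } n\in\mathbb N^k .
$$
When $j=1$ one can take $k=9$ [17]. Fix a recursively enumerable set $\Sigma\subseteq\mathbb N$ which is not recursive, such as the halting set, and put
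$$
\Phi_a(\nu)=2P(a,\nu)^2-1 .
$$
Then $\Phi_a\ge0$ on $\mathbb N^k$ iff $a\notin\Sigma$.

**Theorem 5.1.** *There are an integer $r$ and an algorithm which associates to each $a\in\mathbb N$ an operator $H_a$ of the form 1.2, with $r\times r$ integer matrices $A_0,A_1,A_2$, having the following properties.*

(i) *If $a\notin\Sigma$, there are $c,K>0$ such that $\operatorname{dist}(0,\sigma_\alpha(H_a))\ge c\,|\sin\pi\alpha|^K$ for every $\alpha$.*

(ii) *If $a\in\Sigma$, then $0\in\sigma_\alpha(H_a)$ for a sequence of positive rational numbers $\alpha$ tending to zero.*

*In particular, it is undecidable whether $0\notin\sigma_\alpha(H)$ for all $\alpha\neq0$.*

*Proof.* Let $T$ be the rational function given by Theorem 4.3 for $\Phi_a$, and let $H_a$ be the pencil given by Proposition 2.3. A self-adjoint pencil over $\Gamma$ has the form 1.2. If $a\notin\Sigma$ then $T$ is regular, hence so is $H_a$, and this is (i). Part (ii) follows from Theorem 4.3 (ii).

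The number of variables and the degree bound can be chosen independently of $a$. Then $a$ enters 3.8 only through the numerical values of $\phi$ and $R$. These values do not affect the size of the pencils constructed in section 2. ∎

**Theorem 5.2.** *There is an algorithm which associates to each $a\in\mathbb N$ a self-adjoint element $f_a\in\mathbb Z\Gamma$, such that $f_a$ is positive in $C^*(\Gamma)$ iff $a\notin\Sigma$. In particular, positivity is undecidable in $\mathbb Z\Gamma$.*

*Proof.* Apply Proposition 2.5 with $T_0$ equal to the function $T$ of the preceding proof and $T_1=0$. If $a\notin\Sigma$, the resulting element is positive at every point with $\alpha\ne0$, and such points are dense. If $a\in\Sigma$, it fails to be positive at some point by Theorem 4.3 (ii). ∎

*Remarks.* If $f=f^*$ is not positive, then some finite section of some $f(\alpha,x)$ has a negative eigenvalue. For sections of a given size this can be tested, for all $(\alpha,x)$ at once, by Tarski's procedure. So the finite section method eventually detects every failure of positivity. Theorem 5.2 says that *there is no computable bound on the size of the sections one has to examine*.

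Let $B$ be the sum of the absolute values of the coefficients of $f$. Then $f\ge0$ iff $\|1-f/B\|\le1$. Thus, although norms of elements of $\mathbb Q\Gamma$ can be computed to any accuracy [9], one cannot decide whether such a norm is at most 1. An element of $\mathbb Q\Gamma$ can be viewed as an explicit difference scheme in one space variable, with trigonometric polynomial coefficients and mesh width $\alpha$. In this language, it is undecidable whether a scheme is $\ell^2$-contractive for all mesh widths.

**Corollary 5.3.** *Let $\Lambda$ be a finitely generated group of polynomial growth. Positivity in $C^*(\Lambda)$ of self-adjoint elements of $\mathbb Z\Lambda$ is decidable iff $\Lambda$ is virtually abelian.*

*Proof.* Suppose that $\Lambda$ has a subgroup $\mathbb Z^d$ of finite index. A choice of coset representatives turns the regular representation of $f\in\mathbb Z\Lambda$ into multiplication by a computable matrix of trigonometric polynomials on $\mathbb T^d$. Tarski's procedure decides whether this matrix is everywhere positive.

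Suppose that $\Lambda$ is not virtually abelian. By Gromov's theorem [12] it has a torsion-free nilpotent subgroup of finite index, and this subgroup is not abelian. In it, choose an element $u$ of the second center which is not central, and an element $v$ which does not commute with $u$. Their commutator is central and has infinite order. The resulting homomorphism $\Gamma\to\Lambda$ is injective on the center of $\Gamma$. It is therefore injective, since every nontrivial normal subgroup of a nilpotent group meets the center. The regular representation of $\Lambda$ restricts to a multiple of that of $\Gamma$, so Theorem 5.2 applies. ∎

By Artin's solution of Hilbert's seventeenth problem, a nonnegative trigonometric polynomial becomes a sum of squares after multiplication by a suitable nonzero square. The corresponding assertion for $\Gamma$ is false.

**Corollary 5.4.** *There is a positive element $f\in\mathbb Z\Gamma$ such that, for every nonzero $g\in\mathbb C\Gamma$, the element $g^*fg$ is not a finite sum $\sum g_j^*g_j$ with $g_j\in\mathbb C\Gamma$.*

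*Proof.* A nonzero $g$ vanishes identically in $x$ for only finitely many $\alpha$. By Lemma 2.4, an identity $g^*fg=\sum g_j^*g_j$ therefore implies that $f\ge0$. Once the supports and the number of terms are bounded, the existence of such an identity is decidable by Tarski's procedure.

If every positive $f\in\mathbb Z\Gamma$ satisfied such an identity, we could decide positivity by searching simultaneously for the identity and for a finite section with a negative eigenvalue. This contradicts Theorem 5.2. ∎

**Theorem 5.5.** *Let $0<\lambda_*<1$ be a real number for which the set of rational numbers below $\lambda_*$ is recursively enumerable. There are self-adjoint elements $f_0,f_1\in\mathbb Z\Gamma$ such that, for $0\le\lambda\le1$,*
$$
f_0+\lambda f_1\ge0\iff\lambda\ge\lambda_* .
$$

Such numbers need not be computable [23]. An example is $\sum_{a\in\Sigma}4^{-a}$.

*Proof.* Choose an integer polynomial $P'$ such that, for $a,b\in\mathbb N$, the equation $P'(a,b,n)=0$ has a solution in positive integers iff $a/b<\lambda_*$. Regard $a,b,n$ all as variables, and put
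$$
\Phi_\lambda(a,b,n)=\lambda b-a+aP'(a,b,n)^2 .
$$
At a positive integer point where $P'\ne0$ this is nonnegative. At one where $P'=0$ it equals $\lambda b-a$. So $\Phi_\lambda$ is nonnegative at all positive integer points iff $\lambda\ge\lambda_*$.

The same degree bound, the same markers and the same integer $R$ serve for all $\lambda\in[0,1]$. Then $\lambda$ enters 3.8 only through $\phi$. Hence the operator of Theorem 4.3 has the form $T_0+\lambda T_1$, where $T_0$ and $T_1$ are self-adjoint rational functions. The result follows from Theorem 4.3 and Proposition 2.5. ∎

*Remarks.* Our operators are block tridiagonal, or scalar with a wide band. We do not know whether similar results hold for scalar Schrödinger operators.

The construction also depends on the degeneration which occurs as $h\to0$. For that reason it does not settle whether invertibility in the whole of $C^*(\Gamma)$ is decidable, a question which arises in the study of expansive actions [19]. Nor does it settle whether positivity is decidable in a single irrational rotation algebra.

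## 6. Appendix. Fixed irrational angles

So far the small parameter has been the angle itself. If there are several degrees of freedom then one of the coordinates can play that role, and the angle can be fixed.

A system with $d$ degrees of freedom is discretized in the algebra $\mathcal A_\alpha^{\otimes d}$, with generators $U_1,V_1,\dots,U_d,V_d$. By the *positivity problem* for this algebra we mean the problem of deciding whether a given self-adjoint polynomial in the generators and their adjoints, with integer coefficients, is positive. For rational $\alpha$ it is decidable, again by Floquet theory and Tarski's procedure.

**Theorem 6.1.**

(i) *For every irrational $\alpha$, the positivity problem for $\mathcal A_\alpha^{\otimes11}$ is undecidable.*

(ii) *For $\alpha$ in a dense $G_\delta$ set, the positivity problem for $\mathcal A_\alpha\otimes\mathcal A_\alpha$ is undecidable.*

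*Proof.* The assignment $U\mapsto U_1$, $V\mapsto V_1$, $Y_j\mapsto V_{j+1}$ embeds $\mathcal A_\alpha\otimes C(\mathbb T^l)$ in $\mathcal A_\alpha^{\otimes(l+1)}$. So the image of $f\in\mathbb ZG$ is positive iff $f(\alpha,x,y)\ge0$ for all $x,y$. Let $\Phi_a$ be as in section 5, with $k=9$.

In each case we will specify rational markers, form the counting operator $T$ for $\nu_1\cdots\nu_k\Phi_a$, and let $f_a\in\mathbb ZG$ be the element given by Proposition 2.5. This element does not depend on $\alpha$. If $a\notin\Sigma$, it is positive for every $\alpha$ by Theorem 3.9 (i). It remains to consider $a\in\Sigma$, and for such an $a$ we fix $n\in\mathbb N^k$ with $\Phi_a(n)<0$.

(i) Take $l=k+1=10$, $h=\sin^2\pi y_l$, $\epsilon=h/2$ and $m=2S+1$. Put $g(\xi)=h^{2m}/(h^{2m}+\sin^{2m}\pi\xi)$ and
$$
s_0(t)=g(x+t\alpha),\qquad s_i(t)=g(x+t\alpha-y_i),\qquad a_i=1,\qquad 1\le i\le k.
$$
Let $t_i=n_1+\dots+n_i$, and choose $x=0$ and $y_i=t_i\alpha$ for $i\le k$. Now let $y_l\to0$. Since $\alpha$ is irrational, the marker $s_i$ equals 1 at $t_i$ and is $O(h^{2m})$ at the other sites of $[0,t_k]$, for $0\le i\le k$. Thus for small $y_l\ne0$ the site 0 is successful, $\nu(0)=n$, and the hypotheses of Theorem 3.9 (ii) hold. Hence $\langle Te_0,e_0\rangle<0$ when $y_l$ is small enough. By Proposition 2.5, the image of $f_a$ is not positive.

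(ii) Take $l=1$ and $h=\sin^2\pi y$. Use the markers 4.2 with this $h$, and with $z(y)$ in place of $z(\alpha)$. Let $\mathcal O_a$ be the set of $\alpha$ for which the image of $f_a$ is not positive. This set is open, because the matrix entries of $f_a(\omega)$ are continuous.

Let $N$ be a large prime, let $0<p_1<N$, and put $y=1/N$. Apply Lemma 4.1 to $\alpha_1=p_1/N$ and the constant function $z(1/N)$. The estimates of that lemma are uniform in $p_1$. The proof of Theorem 4.3 (ii) then shows that $T$ fails to be positive at a point with $\alpha=p_1/N+O(N^{-4})$. Hence $\mathcal O_a$ is dense.

For $\alpha$ in the dense $G_\delta$ set $\bigcap_{a\in\Sigma}\mathcal O_a$, the image of $f_a$ is positive iff $a\notin\Sigma$. ∎
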